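\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Roughness of random-bond Ising interfaces]{Power-law roughness for interfaces of the random-bond Ising model:\\ the Flory lower bound in almost every direction}
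\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small\textsc{Abstract.}
We consider the Ising ferromagnet on $\Z^D$ with IID couplings, in a cylinder of radius $L$ whose boundary spins change sign across a hyperplane. Huse and Henley predicted in 1985 that for $D<5$ the disorder makes the resulting interface fluctuate by a power of $L$. We prove this for $D=2,3,4$ and almost every orientation of the hyperplane, with the Flory value $(5-D)/5$ as a lower bound on the exponent. The disorder may be arbitrarily weak, and the result holds for ground states and at almost every positive temperature. For $D=3$ and $D=4$ the bounds are $0.4$ and $0.2$, while simulations give $0.41$ and $0.22$. For $D=2$ we obtain the bound $3/5$ for point-to-point geodesics of first-passage percolation.}

\medskip

\noindent{\small\textsc{Résumé.}
Nous montrons que, dans presque toute direction, les interfaces du modèle d'Ising ferromagnétique à couplages aléatoires sur $\Z^D$, $D=2,3,4$, ont un exposant de rugosité au moins égal à $(5-D)/5$. Le résultat vaut à température nulle et à presque toute température positive, même si le désordre est très faible.}

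\section{Introduction}

\subsection{Domain walls and random bonds}

Give each edge of $\Z^{d+1}$ an independent random coupling $J_e\ge0$. Take a large cylinder, and fix the spins outside it to be $+1$ below a hyperplane and $-1$ above. The two phases are then separated, inside the cylinder, by a $d$-dimensional interface. At zero temperature this interface is the cut of least total weight with the given rim. It is a minimal surface in a random medium, and for $d=1$ it is a geodesic of first-passage percolation on the dual lattice.

The interface has an interest in staying flat, to keep its area small. It also has an interest in bending towards places where the couplings are weak. We study the outcome of this competition on the lattice itself, with overhangs allowed and without any elastic approximation.

\subsection{Roughness and the Flory exponent}

Huse and Henley \cite{HH} predicted that when $d<4$ an interface of linear size $L$ moves a distance $L^\xi$ away from its hyperplane, for some \emph{roughness exponent} $\xi>0$. A first guess for $\xi$ goes as follows \cite{K,N}. A displacement by $H$ should cost an energy $H^2L^{d-2}$. The average coupling in a slab of thickness $H$ fluctuates by $(L^dH)^{-1/2}$, so that choosing a good slab should save $L^{d/2}H^{-1/2}$. The two terms balance at $H=L^\zeta$, where
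\begin{equation}
 \zeta:=\frac{4-d}{5}
\end{equation}
is called the \emph{Flory exponent}. It is believed to lie slightly below the true one.

On the lattice, the difficulty is the quadratic cost. Lifting a piece of the interface by hand costs $HL^{d-1}$, and for $d\ge2$ this is already as large as anything one can hope to save. The purpose of this paper is to get past this obstacle and to prove that $\xi\ge\zeta$ in almost every direction.

\section{Model and results}

\subsection{Model}

Throughout, $d\in\{1,2,3\}$. Sites of $\Z^{d+1}$ are written $(x,z)$ with $x\in\Z^d$ and $z\in\Z$. The couplings $(J_e)$ are IID and nonnegative, with law $\P$ and expectation $\E$. For an integer $L\ge 3$ set
\[
 \Lambda_L:=\{x\in\Z^d:|x|\le L\},\qquad \cC_L:=\Lambda_L\times\Z ,
\]
where $|\cdot|$ is the Euclidean norm. Let $\partial\Lambda_L$ be the set of points outside $\Lambda_L$ with a neighbor in $\Lambda_L$, and $E_L$ the set of edges with at least one endpoint in $\cC_L$. For $\sigma\in\{-1,1\}^{\Z^{d+1}}$, let $\partial\sigma$ be the set of edges of $E_L$ across which $\sigma$ changes sign, and
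\begin{equation}
 \cH_L(\sigma):=\sum_{e\in\partial\sigma}J_e .
\end{equation}

Given $w:\Z^d\to\R$, define $\eta^w(x,z):=1$ if $z\le w(x)$ and $\eta^w(x,z):=-1$ otherwise. Let $\Omega^w_L$ be the set of configurations obtained from $\eta^w$ by flipping finitely many spins of $\cC_L$. A \emph{hyperplane} is a pair $\pi=(p,v)\in\R^d\times\R$, which we identify with the function $\pi(x)=p\cdot x+v$. We call $p$ its slope, and write $\dd\pi=\dd p\dd v$ and
\[
 \Pi_P:=\{|p|\le P\}\times[0,1].
\]
Every edge is of the form $\{u,u+\mathbf e_i\}$ for a unique site $u$, its \emph{base}. The slab $\cS_r(\pi,H)$ is the set of edges whose base $(x,z)$ satisfies $|x|\le r$ and $|z-\pi(x)|\le H$.

\medskip

At zero temperature we assume that
\begin{equation}\label{hyp0}
 \text{the law of $J_e$ has no atom and }\ \E[J_e^2]<\infty .
\end{equation}
Then $\cH_L$ has almost surely a unique minimizer $\sigma_L^\pi$ in $\Omega_L^\pi$ (Lemma \ref{peierls}). The interface is $\Sigma_L^\pi:=\partial\sigma^\pi_L$, and we set
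\begin{equation}
 N_L(\pi,H):=\frac{|\Sigma_L^\pi\cap\cS_{L/2}(\pi,H)|}{|\Lambda_{L/2}|}.
\end{equation}
The interface cuts every column $\{x\}\times\Z$ of the cylinder. If $N_L(\pi,H)$ is small, then most columns above $\Lambda_{L/2}$ are cut only at distance more than $H$ from $\pi$.

\medskip

At inverse temperature $\beta\in(0,\infty)$ we assume instead that
\begin{equation}\label{hyp1}
 \text{$J_e$ is bounded and not almost surely constant.}
\end{equation}
This includes diluted and two-valued couplings. Consider the Gibbs measure with weight $e^{-\beta\cH_L}$ in which the spins outside $\Lambda_L\times[-M,M]$ are frozen to $\eta^\pi$, respectively to $+1$. We denote its limit as $M\to\infty$ by $\mu^\pi_L$, respectively $\mu^+_L$ (see Appendix \ref{apppos}). The interface is located by the excess of broken bonds that it produces:
\begin{equation}
 I_\pi(e):=\mu_L^\pi(e\in\partial\sigma)-\mu_L^+(e\in\partial\sigma)\ge0,\qquad
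 N_L^\beta(\pi,H):=\frac1{|\Lambda_{L/2}|}\sum_{e\in\cS_{L/2}(\pi,H)}I_\pi(e).
\end{equation}

\subsection{Review of known results}

We first give a definition of the exponent that does not depend on the boundary condition. Let $\cA_L(\pi,H)$ be the event that there is a configuration $\tau$ such that
\begin{itemize}
 \item $\eta^{\pi-H}\le\tau\le\eta^{\pi+H}$ on $(\Lambda_L\cup\partial\Lambda_L)\times\Z$;
 \item $\cH_L(\tau)$ cannot be lowered by flipping finitely many spins of $\cC_L$.
\end{itemize}
Thus $\cA_L(\pi,H)$ says that \emph{some} minimal surface crosses the cylinder within distance $H$ of $\pi$. Its boundary condition may depend on the couplings. Set
\begin{equation}
 \xi_0(p):=\sup\big\{\xi\ :\ \P[\cA_L((p,0),L^\xi)]\to0\text{ as }L\to\infty\big\}.
\end{equation}
A lower bound on $\xi_0(p)$ applies to $\Sigma_L^\pi$, to interfaces in larger domains of any shape, and to infinite-volume ground states.

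The predicted exponent is $2/3$ for $d=1$ \cite{HH}, and about $0.208\,(4-d)$ for $d$ close to $4$ \cite{F}. Computations of minimal cuts \cite{M} give $0.41\pm0.01$ for $d=2$ and $0.22\pm0.01$ for $d=3$. Without disorder, interfaces with $d=2$ are expected to be at most logarithmically rough; see \cite{LL} for recent progress.

For $d=1$, Licea, Newman and Piza \cite{LNP} proved the lower bound $1/3$ for point-to-point geodesics. They proved $3/5$ for a weaker notion of exponent, built on point-to-line geodesics with a varying line. See \cite{ADH} for a discussion of these definitions.

For $d\ge2$, Bovier and K\"ulske studied horizontal interfaces in the solid-on-solid approximation. They proved rigidity at weak disorder for $d\ge3$ \cite{BK1}, and the absence of translation-covariant states for $d=2$ \cite{BK2}, the latter by the method of Aizenman and Wehr \cite{AW}. Bassan, Gilboa and Peled \cite{BGP} proved that in the Ising model itself the horizontal ground-state interface is rigid when $d\ge3$ and the couplings are sufficiently concentrated.

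The closest work to ours is that of Dembin, Elboim, Hadas and Peled \cite{DEHP}. They prove the lower bound $(4-d)/5$ and the upper bound $(4-d)/4$ for a \emph{harmonic} model, in which the interface is a real-valued function with quadratic elastic energy. That model has an exact symmetry under shears, and the cost $H^2L^{d-2}$ follows from it. The Ising model has no such symmetry. To our knowledge, no power-law lower bound was available for it in dimension $3$ or $4$, in any direction.

Our strategy comes from Lacoin's proof of superdiffusivity for Brownian motion among correlated Poissonian traps \cite{L}, which builds on \cite{LNP}. He compares a tube with slightly rotated copies of it, at a cost quadratic in the angle. He then penalizes the tube by adding as many traps as can be hidden in the natural fluctuations of the environment. His first step uses rotational invariance. The new ingredient here is a substitute for it on the lattice, Lemma \ref{wave}.

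\subsection{Main results}

Set
\begin{equation}
 W_L:=L^{\zeta}(\log L)^{-1/5}.
\end{equation}
The first result says that only a small part of the interface lies within $o(W_L)$ of the hyperplane.

\begin{theorem}[Typical heights]\label{main}
Assume \eqref{hyp0}. For every $P\ge1$ there is a constant $C$ such that for all large $L$ and all $H\ge\log L$,
\begin{equation}
 \int_{\Pi_P}\E[N_L(\pi,H)]\dd\pi\le \frac{CH}{W_L}.
\end{equation}
\end{theorem}

The second one concerns a fixed slope and all boundary conditions at once.

\begin{theorem}[Lower bound on the roughness exponent]\label{flat}
Assume \eqref{hyp0}. For Lebesgue-almost every $p\in\R^d$ one has $\xi_0(p)\ge(4-d)/5$. More precisely, for almost every $p$ and every $\xi\in(0,\zeta)$, as $L\to\infty$,
\begin{equation}
 \sup_{v\in\R}\P\big[\cA_L((p,v),L^\xi)\big]\le\exp\big(-L^{d(1-\xi/\zeta)-o(1)}\big).
\end{equation}
\end{theorem}

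\begin{corollary}\label{fpp}
Consider first-passage percolation on $\Z^2$ with weights satisfying \eqref{hyp0}. For almost every $p\in\R$ and every $\xi<3/5$, almost surely, for all large $n$ the geodesic from $(0,0)$ to $(n,\lfloor pn\rfloor)$ goes farther than $n^\xi$ from the line $z=px$.
\end{corollary}

\begin{theorem}[Positive temperature]\label{pos}
Assume \eqref{hyp1}. For every $P\ge1$ and $0<\beta_1<\beta_2<\infty$ there is a constant $C$ such that for all large $L$ and all $H\ge1$,
\begin{equation}
 \int_{\beta_1}^{\beta_2}\int_{\Pi_P}\E[N^\beta_L(\pi,H)]\dd\pi\dd\beta\le \frac{CH}{W_L}.
\end{equation}
\end{theorem}

\begin{rem}
Some slopes have to be excluded in Theorem \ref{flat}. By \cite{BGP}, its conclusion is false for $d=3$ and $p=0$ when the disorder is weak.
\end{rem}

\begin{rem}
Theorem \ref{pos} also controls the magnetization profile. Suppose that $\mu_L^+(\sigma_u)\ge m>0$ for all $u$, which holds at low temperature if the couplings are bounded away from zero. Put $r(u):=\mu_L^\pi(\sigma_u)/\mu_L^+(\sigma_u)$, a ratio which equals $1$ in the plus phase and $-1$ in the minus phase. By \eqref{leb} below, $|r(u)-r(u')|\le 2m^{-2}I_\pi(\{u,u'\})$ for neighbors $u,u'$. So, averaged as in the theorem, the total variation of $r$ along a column within distance $H$ of $\pi$ is $O(H/W_L)$.
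\end{rem}

\subsection{Further questions}

The proof does not identify the exceptional slopes. In particular we do not obtain a power law for the horizontal interface in $\Z^3$, although one is expected there. We also prove no upper bound on the exponent. In the marginal case $d=4$ the two energies in the Flory argument are of the same order in $L$, and our estimate gives no information on typical heights.

\section{Proof of Theorems \ref{main} and \ref{flat}}

\subsection{Sketch of proof}

We regard the ground-state energy
\begin{equation}\label{defF}
 F(w):=\inf_{\sigma\in\Omega^w_L}\cH_L(\sigma)
\end{equation}
as a function of the boundary heights $w\in\R^{\partial\Lambda_L}$, and then as a function of the hyperplane.

In Section \ref{sectilt} we show that, in every environment, $F$ is almost a subsolution for the wave operator
\begin{equation}
 \Box:=\Delta_p-L^2\partial_v^2 .
\end{equation}
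Since $\Box F$ is essentially nonnegative, its size is controlled by its mean, and this is $O(L^d)$ on average over $p$. In this sense a tilt of order $H/L$ combined with a shift of order $H$ costs $H^2L^{d-2}$.

In Section \ref{secchange} we change the law of the couplings in a slab by an amount which is hidden in their natural fluctuations. This cannot change the mean of $\Box F$ by much.

In Section \ref{seceffect} we compute the same change of mean in another way. Making the bonds of a slab stiffer raises $F$ in proportion to the area of the interface in that slab. This yields a bound on the second derivative of the averaged density of the interface. A nonnegative function with bounded integral and small second derivative is small, and the theorem follows.

\medskip

These steps use only the four properties below, so they will also apply at positive temperature. Let $J^*(u)$ be the sum of the couplings of the edges containing the site $u$, and let $b>0$.
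\begin{itemize}
 \item[(F1)] $F(w)$ depends on $w$ only through $(\lfloor w(y)\rfloor)_{y\in\partial\Lambda_L}$, and
 \[F(w\vee w')+F(w\wedge w')\le F(w)+F(w').\]
 \item[(F2)] $F$ is unchanged if $w$ and the couplings are both moved up by one unit.
 \item[(F3)] $|F(\pi)|\le b\,\cH_L(\eta^\pi)$. When one coordinate $w(y)$ crosses an integer $k$, the jump of $F$ is at most $bJ^*(y,k)$ in absolute value.
 \item[(F4)] $F$ is nondecreasing in each $J_e$.
\end{itemize}
They hold for \eqref{defF} with $b=1$. For (F1), use $\eta^{w\vee w'}=\eta^w\vee\eta^{w'}$, the same identity for minima, and the inequality
\begin{equation}\label{submod}
 \cH_L(\sigma\vee\sigma')+\cH_L(\sigma\wedge\sigma')\le\cH_L(\sigma)+\cH_L(\sigma'),
\end{equation}
which is checked edge by edge. For (F3), note that only the boundary spin at $(y,k)$ changes. The other two are clear.

Fix $s_0$ such that $0<\P[J_e\le s_0]<1$, and define
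\begin{equation}
 \psi(s):=\ind_{\{s>s_0\}}-\P[J_e>s_0],\qquad \nu_\pi(e):=\E[F(\pi)\psi(J_e)].
\end{equation}
Let $J'$ be an independent copy of $J_e$, and let $F^s$ be the value of $F(\pi)$ when $J_e$ is set to $s$. Then
\begin{equation}\label{nurep}
 \nu_\pi(e)=\E\big[(F^{J_e}-F^{J'})\ind_{\{J'\le s_0<J_e\}}\big],
\end{equation}
which is nonnegative by (F4). We view $\nu_\pi$ as a measure on edges. It will play the role of the density of the interface, as such covariances do in \cite{WA,NP}. Its normalized mass is
\begin{equation}
 \cM:=L^{-d}\int_{\Pi_{P+3}}\nu_\pi(E_L)\dd\pi .
\end{equation}

\begin{proposition}\label{key}
Suppose that $\E[J_e^2]<\infty$ and that $F$ satisfies {\rm(F1)--(F4)}. Then for all $L\ge3$ and $H\ge1$,
\begin{equation}\label{keyeq}
 \int_{\Pi_P}\nu_\pi\big(\cS_{3L/4}(\pi,H)\big)\dd\pi\le C(1+\cM)\,\frac{L^dH}{W_L},
\end{equation}
where $C$ depends only on $d$, $P$, $b$ and the law of the couplings.
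\end{proposition}

From now on, $c$ and $C$ denote positive constants with this same dependence.

\subsection{Using tilted boundary conditions}\label{sectilt}

Let $\theta_0$ and $\varphi$ be smooth probability densities supported in the unit balls of $\R^d$ and $\R$, and set $\theta(p,v):=L^d\theta_0(Lp)\varphi(v)$. Let $\chi:\R^d\to[0,1]$ be smooth, equal to $1$ for $|p|\le P+1$ and to $0$ for $|p|\ge P+2$. With $*$ denoting convolution in the variable $\pi$, define
\begin{equation}
 X(\pi):=\Box(\theta*F)(\pi)=\int\Box\theta(\pi')F(\pi-\pi')\dd\pi' .
\end{equation}
For $|p|\le P+3$ the set $\partial\eta^\pi$ has at most $CL^d$ edges, so (F3) gives $\E[F(\pi)^2]^{1/2}\le CL^d$. As $\int|\Box\theta|\le CL^2$, we get
\begin{equation}\label{crude}
 \E[X(\pi)^2]^{1/2}\le CL^{d+2}\qquad\text{for }|p|\le P+2 .
\end{equation}
In $L^1$, and on average over the slope, one can gain a factor $L^2$.

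\begin{lemma}\label{wave}
One has
\begin{equation}
 \int_{\R^d\times[0,1]}\chi(p)\,\E|X(\pi)|\dd\pi\le CL^d .
\end{equation}
\end{lemma}

\begin{proof}
Fix the couplings. For $\eps\in(0,1)$ let $\varphi_\eps:=\eps^{-1}\varphi(\cdot/\eps)$, and let $F_\eps$ be obtained by convolving $F$ with $\varphi_\eps$ in each coordinate of $\R^{\partial\Lambda_L}$. This function is smooth and satisfies the inequality in (F1). Writing $\partial_y$ for the derivative in $w(y)$, we therefore have
\begin{equation}
 \partial_y\partial_{y'}F_\eps\le0\qquad\text{for }y\ne y'.
\end{equation}
Let $f_\eps(p,v)$ be the value of $F_\eps$ at $w(y)=p\cdot y+v$. By the chain rule,
\[
 \Delta_pf_\eps=\sum_{y,y'}(y\cdot y')\,\partial_y\partial_{y'}F_\eps,\qquad
 \partial_v^2f_\eps=\sum_{y,y'}\partial_y\partial_{y'}F_\eps .
\]
In the next sum the diagonal terms vanish. Expanding $|y-y'|^2$ gives
\begin{equation}\label{subsol}
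 0\le-\frac12\sum_{y,y'}|y-y'|^2\,\partial_y\partial_{y'}F_\eps=\Box f_\eps-\partial_v\rho_\eps,
 \qquad\rho_\eps(\pi):=\sum_y(|y|^2-L^2)\,\partial_yF_\eps(\pi).
\end{equation}

The remainder $\rho_\eps$ is small because the cylinder is round: $0\le|y|^2-L^2\le3L$ on $\partial\Lambda_L$. By the bound on jumps in (F3),
\[
 |\rho_\eps(\pi)|\le3bL\sum_{y}\sum_{k\in\Z}J^*(y,k)\,\varphi_\eps(\pi(y)-k).
\]
On the support of $\theta$ we have $|\pi'(y)|\le3$ for all $y\in\partial\Lambda_L$. Moreover $\int\sup_{v'}|\partial_v\theta(p',v')|\dd p'\le C$. Integrating first in $v'$, we obtain
\[
 |(\partial_v\theta*\rho_\eps)(\pi)|\le Y(\pi):=CL\sum_{y\in\partial\Lambda_L}\ \sum_{k:\,|k-\pi(y)|\le4}J^*(y,k).
\]
Convolving \eqref{subsol} with $\theta\ge0$ thus gives $\Box\theta*f_\eps\ge-Y$. The functions $f_\eps$ are locally bounded, uniformly in $\eps$. They converge to $F(\pi)$ whenever none of the $\pi(y)$ is an integer, hence almost everywhere. Letting $\eps\to0$ we get $X\ge-Y$, and so
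\begin{equation}
 |X|\le X+2Y .
\end{equation}

Since $|\partial\Lambda_L|\le CL^{d-1}$, we have $\E[Y(\pi)]\le CL^d$. The function $U:=\theta*\E[F]$ is smooth, is bounded by $CL^d$ for $|p|\le P+2$, and is $1$-periodic in $v$ by (F2). Hence the term $L^2\partial_v^2U$ integrates to zero, and
\[
 \int_{\R^d\times[0,1]}\chi\,\E[X]\dd\pi=\int_{\R^d\times[0,1]}\chi\,\Box U\dd\pi=\int_{\R^d\times[0,1]}(\Delta\chi)\,U\dd\pi\le CL^d .\qedhere
\]
\end{proof}

\begin{rem}
For $d=1$ the boundary has two points, and \eqref{subsol} is the familiar quadrangle inequality obtained by uncrossing two planar geodesics.
\end{rem}

\subsection{Change of environment: making the bonds of a slab stiffer}\label{secchange}

Let $a=(a_e)$ be a deterministic family with finite support, and $\|a\|^2:=\sum a_e^2$. For small $\delta$, the product $\prod_e(1+\delta a_e\psi(J_e))$ is the density of a new law for the couplings, which favors strong bonds where $a_e>0$. Its second moment is at most $\exp(\delta^2\|a\|^2)$. So the two laws have the same typical events as long as $\delta\|a\|$ is bounded. This is the counterpart of adding traps in \cite{L}.

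We only need the derivative at $\delta=0$ of the new expectation of $X$. The following bound on it is of the same type as the level-one inequality of \cite{T}.

\begin{lemma}\label{change}
For $|p|\le P+2$ and every such $a$,
\begin{equation}
 \Big|\sum_ea_e\E[X(\pi)\psi(J_e)]\Big|\le C\|a\|\Big(\sqrt{\log L}\ \E|X(\pi)|+L^d\Big).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\|a\|=1$. Set $S:=\sum_ea_e\psi(J_e)$. The variables $\psi(J_e)$ are independent, centered and bounded by $1$. Hoeffding's inequality gives $\P[|S|>\lambda]\le2e^{-\lambda^2/2}$, and in particular $\E[S^4]\le C$. By H\"older's inequality,
\[
 |\E[XS]|\le\lambda\,\E|X|+\E[X^2]^{1/2}\,\E[S^4]^{1/4}\,\P[|S|>\lambda]^{1/4}.
\]
Take $\lambda=4\sqrt{\log L}$. The last factor is then at most $2L^{-2}$, and we conclude with \eqref{crude}.
\end{proof}

\subsection{The effect on the energy}\label{seceffect}

We now prove Proposition \ref{key}. Write $W:=W_L\le L$ and $H':=H+2$. The left side of \eqref{keyeq} is at most $\cM L^d$, so we may assume that $H'<W$. In this section, sums over $x$ run over $\Lambda_{3L/4}$.

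Consider the sum of $\nu_\pi(e)$ over the $d+1$ edges based at $(x,z)$. By (F2) it is unchanged when $v$ and $z$ are both increased by one. We can therefore write it as
\[
 \gamma_x(p,z-\pi(x)),
\]
where $\gamma_x:\R^d\times\R\to[0,\infty)$ is locally bounded. Define the smooth nonnegative function
\begin{equation}
 g_x(p,t):=\int\theta(\pi')\,\gamma_x\big(p-p',\,t+\pi'(x)\big)\dd\pi' .
\end{equation}
We will use several times that, for $u$ nonnegative or integrable,
\begin{equation}\label{unfold}
 \int_0^1\sum_{z\in\Z}u(z-p\cdot x-v)\dd v=\int_\R u(t)\dd t .
\end{equation}
On the support of $\theta$ we have $|p'|\le1$ and $|\pi'(x)|\le2$. With \eqref{unfold} this gives
\begin{gather}
 \int_{\Pi_P}\nu_\pi\big(\cS_{3L/4}(\pi,H)\big)\dd\pi\le\sum_x\int_{\R^d}\int_{-H'}^{H'}\chi(p)g_x(p,t)\dd t\dd p=:Q,\label{low}\\
 \sum_x\int_{|p|\le P+2}\int_\R g_x(p,t)\dd t\dd p\le\cM L^d.\label{mass}
\end{gather}
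It remains to bound $Q$.

By the definition of $g_x$,
\[
 \sum_{e\text{ based at }(x,z)}\E\big[(\theta*F)(\pi)\,\psi(J_e)\big]=g_x(p,\,z-p\cdot x-v).
\]
Apply $\Box$ to both sides, with $(x,z)$ fixed. We obtain
\begin{equation}\label{ident}
 \sum_{e\text{ based at }(x,z)}\E[X(\pi)\psi(J_e)]=(\cD_xg_x)(p,\,z-\pi(x)),
\end{equation}
where
\[
 \cD_x:=\Delta_p-2\,x\cdot\nabla_p\,\partial_t-(L^2-|x|^2)\,\partial_t^2 .
\]

Next we choose the profile of the perturbation. Let $\kappa$ be the even $C^1$ function, with Lipschitz derivative, which vanishes outside $[-W,W]$ and satisfies
\begin{equation}
 -\kappa''=\frac{\ind_{[-H',H']}}{2H'}-\frac{\ind_{[-W,W]}}{2W}.
\end{equation}
It exists because the right side is even and has integral zero. One has $|\kappa'|\le1/2$ and $0\le\kappa\le W$. For a given $\pi$, set $a_e:=\kappa(z-\pi(x))$ if $e$ is based at $(x,z)$ with $x\in\Lambda_{3L/4}$, and $a_e:=0$ otherwise. Then $\|a\|\le CL^{d/2}W^{3/2}$.

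Apply Lemma \ref{change} for each $\pi$, multiply by $\chi(p)$ and integrate over $\R^d\times[0,1]$. By \eqref{ident}, \eqref{unfold} and Lemma \ref{wave},
\begin{equation}\label{upper}
 \sum_x\iint\chi(p)\kappa(t)\,(\cD_xg_x)(p,t)\dd t\dd p\le CL^{3d/2}W^{3/2}\sqrt{\log L}=\frac{CL^{d+2}}{W}.
\end{equation}
The last equality holds because $W^{5/2}\sqrt{\log L}=L^{2-d/2}$. This is where the Flory exponent enters.

Integration by parts moves $\cD_x$ onto the compactly supported function $\chi\kappa$. As $\frac7{16}L^2\le L^2-|x|^2\le L^2$ and $W\le L\le L^2/W$, we have
\begin{align*}
 \cD_x(\chi\kappa)&=\kappa\,\Delta\chi-2\kappa'\,x\cdot\nabla\chi-(L^2-|x|^2)\chi\,\kappa''\\
 &\ge\frac{7L^2}{32H'}\,\chi(p)\ind_{\{|t|\le H'\}}-\frac{CL^2}{W}\ind_{\{|p|\le P+2\}} .
\end{align*}
Since $g_x\ge0$, inserting this in \eqref{upper} and using \eqref{mass} gives
\[
 \frac{7L^2}{32H'}\,Q\le C(1+\cM)\frac{L^{d+2}}W .
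\]
Together with \eqref{low} and $H'\le3H$, this proves Proposition \ref{key}.\qed

\subsection{Proof of Theorem \ref{main}}

Let $s_1$ be the threshold given by Lemma \ref{peierls}. It satisfies $0<\P[J_e\le s_1]<1$. The law has no atom, so we can take $s_0<s_1$ with $\P[J_e\le s_0]>0$.

Fix $e\in E_L$. Minimizing separately over the configurations with $e\in\partial\sigma$ and with $e\notin\partial\sigma$, we can write $F^s=A+\min(s,T)$, where $A$ and $T$ do not depend on $J_e$. Almost surely, $e\in\Sigma^\pi_L$ if and only if $J_e<T$.

The variable averaged in \eqref{nurep} is at most $J_e\ind_{\{J'<T\}}$. It is at least $s_1-s_0$ on the event $\{J'\le s_0,\ s_1<J_e<T\}$. As $J_e$, $J'$ and $T$ are independent,
\begin{equation}\label{compare}
 c\,\P[e\in\Sigma^\pi_L,\ J_e>s_1]\le\nu_\pi(e)\le\E[J_e]\,\P[e\in\Sigma^\pi_L].
\end{equation}
The upper bound and \eqref{area} show that $\cM\le C$. For $\log L\le H\le L$, the lower bound and \eqref{heavy} show that
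\[
 \E\big|\Sigma_L^\pi\cap\cS_{L/2}(\pi,H)\big|\le C+C\,\nu_\pi\big(\cS_{3L/4}(\pi,CH)\big).
\]
We integrate over $\Pi_P$, apply Proposition \ref{key} and divide by $|\Lambda_{L/2}|$. For $H>L$ the theorem follows directly from \eqref{area}.\qed

\subsection{Proof of Theorem \ref{flat} and Corollary \ref{fpp}}

We first bound the probability of $\cA_\ell$ away from $1$ on an intermediate scale $\ell$, and then use independence.

Let $\ell$ run over the powers of $2$, and set $h_\ell:=W_\ell/(\log\ell)^2$. By Theorem \ref{main}, the integrals $\int_{\Pi_P}\E[N_\ell(\pi,h_\ell)]\dd\pi$ are summable in $\ell$, for every $P$. Hence for almost every $p$,
\[
 \lim_{\ell\to\infty}\int_0^1\E\big[N_\ell((p,v),h_\ell)\big]\dd v=0 .
\]
Fix such a slope. For each large $\ell$ there is then a hyperplane $\pi_\ell=(p,v_\ell)$ with
\begin{equation}\label{half}
 \P[N_\ell(\pi_\ell,h_\ell)\ge1]\le1/2 .
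\end{equation}
We claim that
\begin{equation}\label{threequarters}
 \P[\cA_\ell((p,v),H)]\le3/4\qquad\text{for all $v\in\R$ and all $H>0$ with }2H+2\le h_\ell .
\end{equation}

Choose $v_+,v_-\in v+\Z$ with $v_+-H\in[v_\ell,v_\ell+1)$ and $v_-+H\in(v_\ell-1,v_\ell]$. The two events $\cA^\pm:=\cA_\ell((p,v_\pm),H)$ have the same probability $q$ as the event in \eqref{threequarters}. Let $\sigma:=\sigma_\ell^{\pi_\ell}$. Below, configurations are restricted to $(\Lambda_\ell\cup\partial\Lambda_\ell)\times\Z$, which is all that $\cH_\ell$ depends on.

Suppose that $\cA^+$ occurs, with configuration $\tau$. Then $\tau\ge\sigma$ on $\partial\Lambda_\ell\times\Z$. So $\sigma\vee\tau$ differs from $\tau$ at finitely many sites, all in $\cC_\ell$, and $\cH_\ell(\sigma\vee\tau)\ge\cH_\ell(\tau)$. By \eqref{submod}, $\cH_\ell(\sigma\wedge\tau)\le\cH_\ell(\sigma)$. Since $\sigma\wedge\tau\in\Omega_\ell^{\pi_\ell}$ and the minimizer is unique, we get $\sigma\le\tau\le\eta^{\pi_\ell+2H+1}$. In the same way $\cA^-$ implies $\sigma\ge\eta^{\pi_\ell-2H-1}$.

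On $\cA^+\cap\cA^-$, every column therefore contains an edge of $\partial\sigma$ based within $2H+2$ of $\pi_\ell$, so that $N_\ell(\pi_\ell,h_\ell)\ge1$. By \eqref{half}, $2q-1\le1/2$, which is \eqref{threequarters}.

\medskip

Now let $H=L^\xi$ with $0<\xi<\zeta$, and let $\ell\ge4$ be the smallest power of $2$ with $h_\ell\ge2H+2$. Then $\ell=L^{\xi/\zeta+o(1)}$. There are at least $c(L/\ell)^d$ points $x\in4\ell\Z^d$ with $x+\Lambda_\ell\subset\Lambda_L$. For each of them, $\cA_L((p,v),H)$ implies the translate by $(x,0)$ of $\cA_\ell((p,v+p\cdot x),H)$. These translates depend on disjoint sets of couplings. Thus
\[
 \P[\cA_L((p,v),L^\xi)]\le(3/4)^{c(L/\ell)^d},
\]
and Theorem \ref{flat} is proved.\qed

\begin{proof}[Proof of Corollary \ref{fpp}]
Take $d=1$ and realize the percolation on the dual lattice, each dual edge having the weight of the edge that it crosses. Translate the picture so that the midpoint of the two endpoints is within distance $1$ of the origin, and set $L:=\lfloor n/4\rfloor$. The line of the statement becomes a hyperplane $\pi$ of slope $p$.

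The geodesic contains a subpath $\Gamma$ which joins the lines $x=\pm(L+\frac32)$ and otherwise stays strictly between them. For $|x|\le L+1$, let $\tau(x,z)$ be $1$ or $-1$ according to whether $\Gamma$ crosses the column of $x$ below height $z$ an even or an odd number of times. In these columns, the sign changes of $\tau$ are exactly the edges crossed by $\Gamma$.

After flipping finitely many spins of $\cC_L$, the sign changes are dual to a finite set of edges whose only vertices of odd degree are the two ends of $\Gamma$. Such a set contains a path between these ends, so it weighs at least as much as $\Gamma$. Hence $\cH_L(\tau)$ cannot be lowered.

Take $\xi'>0$ with $\xi<\xi'<3/5$. If $n$ is large and the geodesic stays within $n^\xi$ of the line, then $\tau$ shows that $\cA_L(\pi,L^{\xi'})$ occurs. Theorem \ref{flat} and the Borel--Cantelli lemma finish the proof.
\end{proof}

\appendix

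\section{Estimates}

The following lemma is a standard counting argument of Peierls type.

\begin{lemma}\label{peierls}
Assume \eqref{hyp0} and let $|p|\le P+3$. Almost surely $\cH_L$ has a unique minimizer in $\Omega_L^\pi$, and
\begin{equation}\label{area}
 \E|\Sigma_L^\pi|\le CL^d .
\end{equation}
Moreover there is $s_1$, depending only on $d$ and the law of the couplings, with $0<\P[J_e\le s_1]<1$, such that for large $L$ and $\log L\le H\le L$,
\begin{equation}\label{heavy}
 \E\big|\Sigma_L^\pi\cap\cS_{L/2}(\pi,H)\big|\le C+2\sum_{e\in\cS_{3L/4}(\pi,CH)}\P[e\in\Sigma_L^\pi,\ J_e>s_1].
\end{equation}
\end{lemma}

\begin{proof}
Call two edges adjacent if they belong to a common unit square. This graph has bounded degree, so at most $K^n$ connected sets of $n$ edges contain a given edge, for some $K=K(d)$. As the law has no atom, we can choose $s_1>0$ with $\P[J_e\le s_1]=(4\mathrm eK)^{-2}$. Call a finite set of edges \emph{light} if fewer than half of them satisfy $J_e>s_1$. A given set of $n$ edges is light with probability at most
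\begin{equation}\label{light}
 2^n(4\mathrm eK)^{-n}=(2\mathrm eK)^{-n}.
\end{equation}

Let $\cR$, the rim, be the set of edges of $E_L$ adjacent to an edge outside $E_L$ across which $\eta^\pi$ changes sign. It has at most $CL^{d-1}$ elements. Call a finite set of edges \emph{anchored} if each of its components meets $\cR$.

Let $\sigma\in\Omega_L^\pi$, and suppose that a component $\Gamma$ of $\partial\sigma$ misses $\cR$. Then every unit square contains an even number of edges of $\Gamma$. Unit squares generate all the cycles of $\Z^{d+1}$, so $\Gamma$ is the set of sign changes of some configuration $\tau$. Since $\Gamma$ is finite, we may take $\tau=1$ outside a large box. Following vertical lines, we see that $\tau=1$ outside $\cC_L$. So $\sigma\tau\in\Omega_L^\pi$ and $\partial(\sigma\tau)=\partial\sigma\setminus\Gamma$. The couplings are almost surely positive, so this lowers the energy strictly. We may thus restrict the minimization to configurations for which $\partial\sigma$ is anchored.

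By assigning to each edge of $\cR$ the size of the component of which it is the first rim edge (zero if there is none), we see that there are at most $2^{|\cR|+n}K^n$ anchored sets of size $n$. Let $n_*$ be the supremum of the sizes of light anchored sets, or $0$ if there is none. By \eqref{light}, $\P[n_*\ge n]\le2^{|\cR|+1}\mathrm e^{-n}$, so $\E[n_*]\le CL^{d-1}$. Every anchored set $\Gamma$ satisfies
\[
 |\Gamma|\le n_*+\frac2{s_1}\sum_{e\in\Gamma}J_e .
\]
Hence only finitely many anchored sets have weight at most $\cH_L(\eta^\pi)$. As $\sigma$ is determined by $\partial\sigma$, the minimum is attained, and \eqref{area} follows. The minimizer is unique because distinct finite sets of edges have almost surely distinct weights.

For \eqref{heavy}, set $r:=\lceil(2d+2)\log L\rceil$ and $\cS:=\cS_{L/2}(\pi,H)$, so that $|\cS|\le CL^{d+1}$. By \eqref{light}, the probability that some light connected set with at least $r$ edges meets $\cS$ is at most $C|\cS|\mathrm e^{-r}$. This event contributes at most $C|\cS|^2\mathrm e^{-r}\le C$ to the left side of \eqref{heavy}.

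Suppose that it does not occur. Let $V$ be the set of edges that can be reached from $\Sigma_L^\pi\cap\cS$ in at most $r$ steps inside $\Sigma_L^\pi$. For large $L$ we have $V\subset\cS_{3L/4}(\pi,CH)$, so $V$ misses $\cR$. Since $\Sigma_L^\pi$ is anchored, each component of $V$ has at least $r$ edges. Each also meets $\cS$, so none is light. Therefore
\[
 |\Sigma_L^\pi\cap\cS|\le|V|\le2\,|\{e\in V:J_e>s_1\}|,
\]
which gives \eqref{heavy}.
\end{proof}

\section{The model at positive temperature}\label{apppos}

\subsection{The free energy of the interface}

Let $Z_M^w$ and $\mu_M^w$ be the partition function and the Gibbs measure when the spins outside $\Lambda_L\times[-M,M]$ are frozen to $\eta^w$. Define $Z_M^+$ and $\mu_M^+$ likewise. We always take $M$ larger than $1+\max|w|$, the maximum being over $\Lambda_L\cup\partial\Lambda_L$. Then $Z_M^w$ depends on $w$ only through its integer parts on $\partial\Lambda_L$. We use three classical facts about ferromagnets.
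\begin{itemize}
 \item[(a)] As the volume increases to $\cC_L$, the measures with plus boundary condition converge to a limit $\mu_L^+$, which does not depend on the sequence of volumes \cite[Chapter 3]{FV}.
 \item[(b)] $Z_M^wZ_M^{w'}\le Z_M^{w\vee w'}Z_M^{w\wedge w'}$. This follows from \eqref{submod} and the four functions theorem \cite{AD}: if nonnegative functions on a finite distributive lattice satisfy $f_1(\sigma)f_2(\sigma')\le f_3(\sigma\vee\sigma')f_4(\sigma\wedge\sigma')$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.
 \item[(c)] Lebowitz's inequality \cite{Le}: for all sites $u,u'$,
 \begin{equation}\label{leb}
  \mu^+_M(\sigma_u\sigma_{u'})-\mu^w_M(\sigma_u\sigma_{u'})\ge\big|\mu^+_M(\sigma_u)\mu^w_M(\sigma_{u'})-\mu^+_M(\sigma_{u'})\mu^w_M(\sigma_u)\big| .
 \end{equation}
 In particular $I_M(e):=\mu_M^w(e\in\partial\sigma)-\mu_M^+(e\in\partial\sigma)\ge0$.
\end{itemize}

Set $F_M(w):=-\log(Z_M^w/Z_M^+)$. Multiplying the spins by $\eta^w$ turns the boundary condition into the plus one, and gives
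\begin{equation}\label{gauge}
 F_M(w)=-\log\mu_M^+(G),\qquad G(\sigma):=\exp\Big(-\beta\sum_{e=\{u,u'\}\in\partial\eta^w}J_e\sigma_u\sigma_{u'}\Big).
\end{equation}
It also gives $\mu_M^w(f)=\mu_M^+\big(f(\eta^w\sigma)G\big)/\mu_M^+(G)$ for local $f$. As $G$ is local, (a) shows that $F_M$, $\mu_M^w$ and $I_M$ converge when $M\to\infty$. From now on $F$ denotes the limit of $F_M$.

For $\beta\le\beta_2$ this function satisfies (F1)--(F4) with $b=\beta_2$. Property (F1) follows from (b). Property (F2) and the first part of (F3) follow from \eqref{gauge} and (a). The second part of (F3) holds because flipping the boundary spin at $(y,k)$ changes every energy by at most $J^*(y,k)$. Finally, (F4) follows from (c) and the first of the identities
\begin{equation}\label{deriv}
 \frac{\partial F_M}{\partial J_e}=\beta I_M(e),\qquad\frac{\partial F_M}{\partial\beta}=\sum_{e\in E_L}J_eI_M(e).
\end{equation}

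\subsection{Proof of Theorem \ref{pos}}

Let $\beta\in[\beta_1,\beta_2]$. Constants may now depend on $\beta_1$ and $\beta_2$. As a function of $s=J_e$, the other couplings being fixed,
\[
 I_M(e)=\frac{A\mathrm e^{-\beta s}}{1+A\mathrm e^{-\beta s}}-\frac{A'\mathrm e^{-\beta s}}{1+A'\mathrm e^{-\beta s}}=\frac{(A-A')\mathrm e^{-\beta s}}{(1+A\mathrm e^{-\beta s})(1+A'\mathrm e^{-\beta s})}
\]
for some $A\ge A'\ge0$. Either this vanishes identically, or its logarithmic derivative lies in $[-\beta,\beta]$. Let $J_{\max}$ be an upper bound for the couplings, and let $I^s$ be the value of $I_\pi(e)$ when $J_e$ is set to $s$. Letting $M\to\infty$ we get, for $s,s'\in[0,J_{\max}]$,
\[
 cI^0\le I^s\le CI^0\qquad\text{and}\qquad F^s-F^{s'}=\beta\int_{s'}^sI^{r}\dd r .
\]
The variable $I^0$ is independent of $(J_e,J')$. By \eqref{hyp1} there is $s_0$ with $0<\P[J_e\le s_0]<1$. Both $\E[J_e]$ and $\E[(J_e-J')\ind_{\{J'\le s_0<J_e\}}]$ are then positive. In view of \eqref{nurep}, each of the three quantities
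\begin{equation}\label{three}
 \nu_\pi(e),\qquad\E[I_\pi(e)],\qquad\E[J_eI_\pi(e)]
\end{equation}
lies between $c\,\E[I^0]$ and $C\,\E[I^0]$.

It remains to bound the mass $\cM=\cM(\beta)$, and this is the only place where we average over the temperature. Since $F_M=0$ at $\beta=0$, \eqref{deriv} and \eqref{gauge} give
\[
 \int_0^{\beta_2}\sum_{e\in E_L}J_eI_M(e)\dd\beta\le\beta_2\,\cH_L(\eta^\pi).
\]
By Fatou's lemma the same bound holds for $I_\pi$. Taking expectations and comparing the first and third quantities in \eqref{three}, we obtain $\int_{\beta_1}^{\beta_2}\cM(\beta)\dd\beta\le C$. We now integrate \eqref{keyeq} over $\beta$ and compare the first and second quantities in \eqref{three}. This proves Theorem \ref{pos}.\qed

\end{document}
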